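\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{problem}{Problem}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{Coker}
\DeclareMathOperator{\ind}{ind}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
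\newcommand{\M}{\mathsf M}
\newcommand{\N}{\mathsf N}
\newcommand{\E}{\mathsf E}
\newcommand{\W}{\mathsf W}

\title{\bfseries The tame--wild dichotomy for Artin algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We extend Drozd's tame--wild theorem to Artin algebras over a commutative
artinian local ring with separably closed residue field. The residue
field may be imperfect, and the algebra need not contain a field.
Through strict henselization, the dichotomy applies to every Artin
algebra, in particular to every finite ring.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be a commutative artinian local ring with maximal ideal $\m$ and
residue field $\kappa$, and let $A$ be an Artin $k$-algebra. For $d\ge1$,
let $\ind_dA$ denote the set of isomorphism classes of indecomposable
$A$-modules of length at most $d$ over $k$. A module is \emph{endofinite}
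if it has finite length over its endomorphism ring, and \emph{generic}
if it is moreover indecomposable and of infinite length. Generic modules
arise as limits of one-parameter families in the Ziegler spectrum. They
allow one to count such families without choosing parameters; see
\cite{CBgeneric,Krause}. Put $\Lambda=k\langle x,y\rangle$, and write
$\bar S=S/\m S$ for a $k$-module $S$.

\begin{definition}
The algebra $A$ is \emph{tame} if, for every $d$, the closure of
$\ind_dA$ in the Ziegler spectrum contains only finitely many generic
modules. It is \emph{wild} if there are a finitely generated
$A$-$\Lambda$-bimodule $W$, on which $k$ acts centrally, and a finite
field extension $K/\kappa$ with the following property. Whenever $S$ is
a $\Lambda$-module, free over $k$, such that $K\otimes_\kappa\bar S$ is
an indecomposable $K\langle x,y\rangle$-module, the $A$-module
$W\otimes_\Lambda S$ is indecomposable and determines
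$K\otimes_\kappa\bar S$ up to isomorphism.
\end{definition}

If $\kappa$ is separably closed and $S$ has finite rank, the field $K$
can be omitted from this condition. Every $\kappa\langle x,y\rangle$-module
has the form $\bar S$. Thus a wild algebra contains the problem of
classifying pairs of matrices over $\kappa$.

Drozd proved that a finite-dimensional algebra over an algebraically
closed field is tame or wild, and not both \cite{Drozd}. Crawley-Boevey
gave a proof in terms of bocses \cite{CBbocs} and related the theorem to
generic modules \cite{CBgeneric}. For hereditary algebras over arbitrary
fields, the dichotomy follows from work of Dlab and Ringel
\cite{DR,Ringel}. Over perfect fields, the relation with the algebraic
closure and the parametrization of modules have been studied by Kasjan
\cite{Kasjan}, by Bautista, P\'erez and Salmer\'on \cite{BPS}, and by
P\'erez \cite{Perez}.

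These methods leave out two kinds of algebras. Over an imperfect field,
passage to the algebraic closure can change the representation type.
For example, let $K$ be a purely inseparable extension of degree $p^2$
and exponent one, with $p\ge3$. Then $K$ has just one indecomposable
module, but its scalar extension to the algebraic closure is the wild
algebra with generators $u,v$ and relations $uv=vu$, $u^p=v^p=0$.
Secondly, an algebra over $\mathbb Z/p^n\mathbb Z$ may contain no field.
In both situations the semisimple quotient need not lift to the algebra,
whereas the theory of bocses starts from such a lifting. To our
knowledge, the following problem has remained open in both situations.

\begin{problem}
Does the tame--wild dichotomy hold for Artin algebras?
\end{problem}

Our main result answers this question.

\begin{theorem}\label{main}
Let $A$ be an Artin $k$-algebra, and assume that $\kappa$ is separably
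closed. Then $A$ is tame or wild, and not both.

If $\kappa$ is algebraically closed and $A$ is tame, then for every $d$
there are finitely generated $A[x]$-modules $F_1,\ldots,F_s$ such that
all but finitely many modules in $\ind_dA$ have the form
$F_i/(x-c)^aF_i$. Here $a\ge1$, and $c$ belongs to a fixed set of
representatives of $\kappa$ in $k$.
\end{theorem}

Every Artin algebra is a finite product of algebras over local base
rings. The strict henselization of such a base ring is again artinian
local and has separably closed residue field. Hence the theorem applies
in general.

\begin{corollary}\label{general}
Let $\kappa$ be arbitrary, and let $k'$ be a strict henselization of $k$.
Then $A\otimes_kk'$ is tame or wild, and not both. If it is tame,
then $A$ is tame.
\end{corollary}

Crawley-Boevey conjectured a dichotomy for Artin algebras in which
tameness requires finitely many generic modules of each
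\emph{endolength} \cite{CBendo}. We bound the length of the modules, as
in Drozd's theorem, and we do not prove that stronger conjecture.

The starting point is a method of Chen, Chen, Wen and Xia
\cite[Lemmas~2.5 and~4.2]{CCWX}. To prove the composition-factor
conjecture without a perfectness assumption, they work with families
over a central polynomial ring. The extension groups of such a family
form a Noetherian module, so only finitely many parameters are
exceptional, and this is played against an infinitesimal neighbourhood
of one fibre. We apply the method to pairs of families and to
neighbourhoods of all orders. Central families lift through every step
of a matrix reduction, even when the residue division rings do not.
If there are infinitely many exceptional pairs of parameters, the
extensions between neighbourhoods of one such pair grow linearly with
the order. A count of radical layers then shows that $A$ is wild.

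The reduction follows the outline of Drozd's algorithm, in a form close
to the lift categories of Crawley-Boevey \cite{CBlift}. The idea of
detecting representation type in a single radical layer goes back to
Jans \cite{Jans}.

Section~\ref{sec:prelim} introduces parameter rings, presentations and
stages. Section~\ref{sec:wild} gives criteria for wildness.
Section~\ref{sec:families} constructs the one-parameter families of an
algebra that is not wild. Theorem~\ref{main} and Corollary~\ref{general}are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Until the proof of Corollary~\ref{general}, the field $\kappa$ is
separably closed. Every finite-dimensional division $\kappa$-algebra is
then a purely inseparable field, which we regard as a subfield of a fixed
algebraic closure. For two such fields, $K\otimes_\kappa K'$ is local,
with residue field the compositum $KK'$. Unmarked tensor products are
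over $k$, and $\ell$ denotes length over $k$. Maps are composed from
right to left.

\subsection{Parameter rings}

A \emph{parameter ring} is an \'etale $k[x]$-algebra $\Gamma$ such that
$\bar\Gamma$ is a domain. A \emph{point} is a maximal ideal $\p$ of
$\Gamma$. For each point, fix a monic polynomial $\pi\in k[x]$ whose
reduction generates the prime of $\kappa[x]$ below $\p$, and put
\[
 S_\p^a=(\Gamma/\pi^a\Gamma)_\p\qquad(a\ge1).
\]
The local ring $k[x]/(\pi^a)$ is artinian with separably closed residue
field, so $S_\p^a\cong k[x]/(\pi^a)$. In particular, $S_\p^a$ is free
over $k$ and isomorphic to its $k$-dual as a $\Gamma$-module.

Let $Q_\Gamma$ be the localization of $\Gamma$ at $\m\Gamma$. It is an
artinian local ring, free over $k$. For a finitely generated
$\Gamma$-module $G$, let $\lambda(G)$ be the length of
$G\otimes_\Gamma Q_\Gamma$ over $Q_\Gamma$.

\begin{lemma}\label{genericlength}
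For all but finitely many points $\p$ and all $a\ge1$,
\[
 \ell(G\otimes_\Gamma S_\p^a)=a\,(\deg\pi)\,\lambda(G).
\]
\end{lemma}

\begin{proof}
The finitely many nonzero factors $\m^iG/\m^{i+1}G$ are free over
$\bar\Gamma$ at all but finitely many points. At such a point, $\pi$ acts
injectively on each factor, so lengths modulo $\pi^a$ add up.
\end{proof}

\subsection{Presentations}

A \emph{presentation} $X$ is a homomorphism $f:P_1\to P_0$ of projective
$A$-modules with image in $\rad P_0$. Unless stated otherwise, the $P_i$
are finitely generated. The \emph{size} of $X$ is $\ell(P_1)+\ell(P_0)$.
For a second presentation $X'=(f':P_1'\to P_0')$, put
\[
 \cP(X,X')=\Hom_A(P_1,P_1')\times\Hom_A(P_0,P_0'),\qquad
 \M(X,X')=\Hom_A(P_1,\rad P_0').
\]
Then $\cP$ is a category and $\M$ is a $\cP$-bimodule. The maps
\[
 \delta:\cP(X,X')\longrightarrow\M(X,X'),\qquad
 \delta\theta=\theta f-f'\theta,
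\]
satisfy $\delta(\theta\theta')=(\delta\theta)\theta'+\theta(\delta\theta')$.
A \emph{morphism of presentations} is an element of $\ker\delta$, and
$\cong$ denotes isomorphism of presentations. We write $\Ext(X,X')$ for
the cokernel of $\delta$. For $u\in\M(X,X)$, let $X+u$ be the
presentation $f+u$.

A \emph{family} over a $k$-algebra $R$ is an expression $U=Z+u$, where
$Z=(f:P_1\to P_0)$ is a presentation and $u\in\M(Z,Z)\otimes R$. If $S$
is an $R$-module that is free over $k$, then $f\otimes1+u$ defines a
presentation $U(S):P_1\otimes S\to P_0\otimes S$, possibly infinitely
generated. We have $\coker U(S)=(\coker U)\otimes_RS$, where $\coker U$
is the cokernel of $P_1\otimes R\to P_0\otimes R$. Over a parameter
ring we abbreviate $U(S_\p^a)$ to $U_\p^a$.

Let $U=Z+u$ and $V=Z'+u'$ be families over parameter rings $\Gamma$ and
$\Gamma'$. The formula for $\delta$ defines a
$\Gamma\otimes\Gamma'$-linear map
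\[
 \cP(Z,Z')\otimes\Gamma\otimes\Gamma'\longrightarrow
 \M(Z,Z')\otimes\Gamma\otimes\Gamma'.
\]
Its cokernel $C(U,V)$ is a Noetherian module. Let $\p,\q$ be points with
polynomials $\pi,\pi'$, and let $\n$ be the unique maximal ideal of
$\Gamma\otimes\Gamma'$ above $(\p,\q)$. Since
$\Hom_k(S_\p^a,S_\q^b)\cong S_\p^a\otimes S_\q^b$, right exactness gives
\begin{equation}\label{eq:ext}
 \Ext(U_\p^a,V_\q^b)\cong C(U,V)_\n\big/(\pi^a,\pi'^b)\,C(U,V)_\n .
\end{equation}
We also allow one of the two families to be a single presentation.
In that case its parameter ring is replaced by $k$, and its point, its
exponent and its polynomial are omitted.

\subsection{Stages}

A \emph{stage} consists of a class $\cX$ of presentations and submodules
$\N(X,X')\subseteq\M(X,X')$ for $X,X'\in\cX$. Put
\[
 \cA(X,X')=\{\theta\in\cP(X,X')\mid\delta\theta\in\N(X,X')\}.
\]
Stages are defined recursively. At each stage, $\cA$ will be a
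Krull--Schmidt category with class of objects $\cX$, and $\N$ will be an
$\cA$-bimodule. Indecomposable objects of $\cA$ are called
\emph{vertices}, and $\sim$ denotes isomorphism in $\cA$.

The \emph{initial stage} consists of all presentations, with $\N=\M$.
Every other stage is obtained from it by a finite chain of the following
operations. A \emph{restriction} chooses a set of vertices and keeps the
objects that are isomorphic in $\cA$ to direct sums of them.
A \emph{refinement} replaces $\N$ by an $\cA$-subbimodule $\N'$.
Primes will refer to the refined stage.

\begin{lemma}\label{stage}
Every stage has the following properties.

$(1)$ The class $\cX$ is closed under isomorphisms, direct sums and
summands. The category $\cA$ is Krull--Schmidt, and $\N$ is an
$\cA$-bimodule. A morphism of $\cA$ that is invertible in $\cP$ is
invertible in $\cA$.

$(2)$ If $u\in\N(X,X)$, then $X+u\in\cX$, and the identity maps give
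$X\sim X+u$. Conversely, $X'\sim X$ implies $X'\cong X+u$ for some
$u\in\N(X,X)$.

$(3)$ Let $U=Z+u$ with $Z\in\cX$ and $u\in\N(Z,Z)\otimes R$. With respect
to $k$-bases of $S$ and $S'$, every morphism $U(S)\to U(S')$ is a
column-finite matrix with entries in $\cA(Z,Z)$.
\end{lemma}

\begin{proof}
The assertions hold initially and survive restriction. Consider a
refinement. The Leibniz rule and the formula
$\delta(\theta^{-1})=-\theta^{-1}(\delta\theta)\theta^{-1}$ show that
$\cA'$ is a subcategory of $\cA$ closed under inverses. For
$u\in\N'(X,X)$, the identity is an isomorphism $X\to X+u$ in $\cA$.
Hence $\N'(X,X+u)=\N'(X,X)$, and the identity belongs to $\cA'$.
If $\theta:X'\to X$ is an isomorphism in $\cA'$, then
$\theta f'\theta^{-1}=f+(\delta\theta)\theta^{-1}$. This proves (2).

If $\theta\in\cA'(X,X)$ is idempotent, then $\theta f(1-\theta)$ and
$(1-\theta)f\theta$ belong to $\N'$. Subtracting them from $f$ gives a
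direct sum of presentations. Thus idempotents split in $\cA'$, and (1)
follows.

In (3), write $u_S$ and $u_{S'}$ for the matrices of $u$. A morphism
$\theta$ satisfies $\delta\theta=u_{S'}\theta-\theta u_S$, where $\delta$
is taken for $Z$ and applied entrywise. By induction, $\theta$ has
entries in $\cA$. If $u\in\N'(Z,Z)\otimes R$, then the right side has
entries in $\N'$, so $\theta$ has entries in $\cA'$.
\end{proof}

For $X,X'\in\cX$, let $\E(X,X')$ be the image of $\N(X,X')$ in
$\Ext(X,X')$. Thus
\[
 \E(X,X')\cong\N(X,X')/\delta\cA(X,X').
\]
It is an additive bifunctor for morphisms of presentations, and it can
only decrease under refinement.

We record two formulas. First, let $U=Z+u$ and $V=Z'+u'$ be families over
parameter rings, where $Z,Z'\in\cX$ and the coefficients of $u,u'$ lie
in $\N$. Let $\N'$ be a refinement, and let $\cK\subseteq C(U,V)$ be
the submodule generated by $\N'(Z,Z')$. By Lemma~\ref{stage}(2),
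$U_\p^a$ and $V_\q^b$ are isomorphic in $\cA$ to sums of copies of $Z$
and $Z'$. Since $\N'$ is an $\cA$-bimodule,
\begin{equation}\label{eq:poly}
 \E'(U_\p^a,V_\q^b)\text{ is the image of $\cK$ under \eqref{eq:ext}.}
\end{equation}
Secondly, let $B\subseteq\cP(X,X)$ be a subalgebra, let
$M\subseteq\M(X,X)$ be a $B$-subbimodule containing $\delta B$, and let
$J$ be a nilpotent ideal of $B$. For $u\in M$ and $\varphi\in J$,
conjugation by $1+\varphi$ gives
\begin{equation}\label{eq:conj}
 X+u\cong X+(u+\delta\varphi+v)\qquad\text{for some }v\in JM+MJ.
\end{equation}

\begin{lemma}\label{rigid}
Let $X=X_1\oplus\cdots\oplus X_s$ belong to $\cX$. Suppose that
$X_i\sim Y_i^{n_i}$ for pairwise nonisomorphic vertices $Y_i$, and that
$\E(X,X)=0$. Then $X'\sim X$ implies $X'\cong X$.
\end{lemma}

\begin{proof}
Put $B=\cA(X,X)$, $M=\N(X,X)$ and $J=\rad B$. Then $\delta B=M$, and the
projections $\varepsilon_i$ onto the $X_i$ satisfy
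$\delta\varepsilon_i=0$ and induce the primitive central idempotents of
$B/J$. Using only these properties, we show by induction on $\ell(M)$
that $X+u\cong X$ for all $u\in M$. Assume $M\ne0$.

Put $M_1=JM+MJ$ and $\W=M/(M_1+\delta J)$. The map $\delta$ induces a
surjective derivation $B/J\to\W$ that kills the $\varepsilon_i$. Hence
$\varepsilon_j\W\varepsilon_i=0$ for $i\ne j$. A nonzero bimodule over
the simple algebra $\varepsilon_i(B/J)$ has at least the length of that
algebra, whereas the derivation has a nonzero kernel on it. Hence
$\varepsilon_i\W\varepsilon_i=0$ as well, and $M=M_1+\delta J$.

By \eqref{eq:conj}, each $X+u$ is isomorphic to $X+u_1$ with
$u_1\in M_1$. The subalgebra $B_1=\{b\in B\mid\delta b\in M_1\}$ contains
the $\varepsilon_i$ and satisfies $B_1+J=B$ and $\delta B_1=M_1$.
Since $M_1\ne M$, the induction hypothesis applies to $(B_1,M_1)$.
\end{proof}

\section{Criteria for wildness}\label{sec:wild}

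\subsection{Radical layers}

We first pass from presentations to modules. We then bound the top layer
of $\N$ for an algebra that is not wild, and add up the bounds over all
layers.

\begin{lemma}\label{functor}
Let $U$ be a family over $\Lambda$, and let $K/\kappa$ be finite.
Suppose that there is an additive functor with nilpotent kernel from the
full subcategory of the presentations $U(S)$ to the category of
$K\langle x,y\rangle$-modules, sending $U(S)$ to $K\otimes_\kappa\bar S$.
Then $A$ is wild.
\end{lemma}

\begin{proof}
If $K\otimes_\kappa\bar S$ is indecomposable, then so is $U(S)$.
The term $P_0$ of $U$ is nonzero, since otherwise all $U(S)$ with $S$ of
rank one would be isomorphic. As $A$ is a perfect ring, any presentation
is the direct sum of a minimal presentation of its cokernel and a
presentation $P\to0$. Hence $U(S)$ is minimal. Its cokernel is therefore
indecomposable and determines $U(S)$, and thus $K\otimes_\kappa\bar S$.
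Take $W=\coker U$.
\end{proof}

For an object $X$ of a stage, put $J=\rad\cA(X,X)$ and $M=\N(X,X)$, and
define
\[
 \W(X)=M/(JM+MJ+\delta J).
\]
This is a bimodule over $\cA(X,X)/J$. Replacing $X$ by $X+u$, with
$u\in M$, changes $\delta|_J$ by a map into $JM+MJ$. Hence $\W(X)$ depends
only on the class of $X$ under $\sim$.

\begin{lemma}\label{layer}
Let $Z=\bigoplus_\alpha Y_\alpha$ be a finite sum of pairwise
nonisomorphic vertices, and put
$K_\alpha=\cA(Y_\alpha,Y_\alpha)/\rad$. Let $\W_{\beta\alpha}$ be the
component of $\W(Z)$ from $Y_\alpha$ to $Y_\beta$. If $A$ is not wild,
then, for fixed $\alpha$, the $K_\beta\otimes_\kappa K_\alpha$-modules
$\W_{\beta\alpha}$ with $\beta\ne\alpha$ need at most eight generators
altogether. The same holds for the $\W_{\alpha\beta}$.
\end{lemma}

\begin{proof}
Suppose that nine generators are needed. Then either some
$\W_{\beta\alpha}$ maps onto $(K_\alpha K_\beta)^3$, or there are five
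distinct $\beta_i$ such that $\W_{\beta_i\alpha}$ maps onto
$K_\alpha K_{\beta_i}$. In the first case put
$\beta_1=\beta_2=\beta_3=\beta$. Choose
$w_i\in\N(Y_\alpha,Y_{\beta_i})$ mapping to the $i$th unit vector.

Consider the quiver with arrows $a_i:\alpha\to\beta_i$. To a module $S$
with operators $x,y$ we attach a representation $V(S)$ of this quiver.
In the first case, $V_\alpha=V_\beta=S$, and the arrows are $1,x,y$.
In the second case, $V_\alpha=S^2$ and $V_{\beta_i}=S$, and the arrows
send $(s,s')$ to
\[
 s,\qquad s',\qquad s-s',\qquad xs-s',\qquad ys-s'.
\]
Over any field, $V$ is fully faithful. In the second case this follows
because a morphism preserves the five kernels.

Define a family over $\Lambda$ by
\[
 U(S)=\bigoplus_\gamma Y_\gamma\otimes V_\gamma(S)
       +\sum_iw_i\otimes a_i .
\]
Let $K$ be the compositum of the $K_\gamma$. By Lemma~\ref{stage}(3), a
morphism $\theta:U(S)\to U(S')$ has entries in $\cA$. Its off-diagonal
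blocks are radical. Modulo the radical, its diagonal blocks define
$K$-linear maps
\[
 \theta_\gamma:V_\gamma(K\otimes_\kappa\bar S)\longrightarrow
 V_\gamma(K\otimes_\kappa\bar S').
\]
Take the component from $\alpha$ to $\beta_i$ of the equation which says
that $\theta$ is a morphism, and project it to the $i$th copy of
$K_\alpha K_{\beta_i}$. All terms involving a radical entry vanish, and
we obtain $\theta_{\beta_i}a_i=a_i\theta_\alpha$. Thus the
$\theta_\gamma$ define a $K\langle x,y\rangle$-homomorphism
$K\otimes_\kappa\bar S\to K\otimes_\kappa\bar S'$. This is functorial,
and the kernel consists of matrices with radical entries. By
Lemma~\ref{functor}, $A$ is wild.

For the $\W_{\alpha\beta}$, reverse the arrows and use the five maps
sending $s$ to $(s,0)$, $(0,s)$, $(s,s)$, $(s,xs)$ and $(s,ys)$.
\end{proof}

\begin{lemma}\label{count}
Suppose that $A$ is not wild. Let $X_0,\ldots,X_s$ be objects of a stage,
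no two of which have a common summand in $\cA$, and put
$X=\bigoplus_iX_i$. Suppose that
\[
 \ell\bigl(\cA(X_i,X_i)/\rad\bigr)\le e\quad(0\le i\le s),\qquad
 \bigl(\rad\cA(X,X)\bigr)^\nu=0.
\]
Then $\sum_{i\ge1}\ell\,\E(X_0,X_i)$ and $\sum_{i\ge1}\ell\,\E(X_i,X_0)$
are at most $16e^5\nu$.
\end{lemma}

\begin{proof}
Put $B_0=\cA(X,X)$ and $M_0=\N(X,X)$, and define recursively
\[
 J_t=\rad B_t,\qquad M_{t+1}=J_tM_t+M_tJ_t,\qquad
 B_{t+1}=\{b\in B_t\mid\delta b\in M_{t+1}\}.
\]
Each pair $(B_t,M_t)$ is the value at $X$ of a stage. To obtain the next
one, restrict to the summands of $X$ and refine by
$(\rad\cA)\N+\N(\rad\cA)$. Let $\W_t$ be the bimodule $\W(X)$ at the
$t$th stage. The projections $\varepsilon_i$ belong to every $B_t$, and
no two $X_i$ acquire a common summand. The semisimple quotient of
$\varepsilon_iB_t\varepsilon_i$ is a subquotient of that of
$\varepsilon_iB_0\varepsilon_i$, so its length is at most $e$.

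At each of these stages, $X_0$ is therefore a sum of at most $e$
vertices. Every vertex has multiplicity at most $e$ in $X$, and its
residue field has length at most $e$. Lemma~\ref{layer} gives
\[
 \ell\bigl((1-\varepsilon_0)\W_t\varepsilon_0\bigr)
 \le e\cdot e\cdot8e^2=8e^4.
\]
The module $M_0/\delta B_0$ is filtered by the images of the $M_t$, and
the $t$th factor is a quotient of $\W_t$. It remains to show that
$M_t=0$ for $t\ge2e\nu$.

The chain of subalgebras $B_t$ becomes stationary, and $J_t$ is a
nilpotent ideal of $\sum_{t'\ge t}J_{t'}$. By descending induction,
$I=\sum_tJ_t$ is a nilpotent subalgebra, without identity, of $B_0$.
The ring $B_0/J_0$ is a product of algebras of length at most $e$.
In each of them the powers of the image of $I$ decrease strictly until
they vanish. Hence $I^e\subseteq J_0$ and $I^{e\nu}=0$. Since
$M_t\subseteq\sum_{a+b=t}I^aM_0I^b$, the first bound follows. The second
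is proved in the same way.
\end{proof}

\subsection{Exceptional parameters}

\begin{definition}
Let $U$ be a family over a parameter ring, together with a cofinite set
of points, called \emph{admissible}. We call $U$ \emph{tubular} in a stage
if, for every admissible $\p$, there are pairwise nonisomorphic vertices
$H_\p[j]$, $j\ge1$, and positive integers $r,m,c$ depending on $\p$ such
that the following hold.

(T1) For every $a\ge1$, we have $U_\p^a\in\cX$ and
$U_\p^a\sim H_\p[ra]^m$.

(T2) The residue fields of the rings $\cA(H_\p[j],H_\p[j])$ have length
at most $c$. For every $n$, any composite of $cn$ nonisomorphisms of
$\cA$ between $H_\p[1],\ldots,H_\p[n]$ is zero.
\end{definition}

By Lemma~\ref{stage}(1), condition (T2) survives refinement.

\begin{proposition}\label{exceptional}
Suppose that $A$ is not wild. Let $U$ be tubular in a stage, and let $V$
be a tubular family or a single vertex. Assume that there is a submodule
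$\cK\subseteq C(U,V)$ whose image under \eqref{eq:ext} is
$\E(U_\p^a,V_\q^b)$ for all admissible $\p,\q$ and all $a,b$.
Then, for all but finitely many admissible pairs $(\p,\q)$,
\[
 \E(U_\p^a,V_\q^b)=0\qquad(a,b\ge1).
\]
The same holds with the arguments interchanged.
\end{proposition}

\begin{proof}
The support of the Noetherian module $\cK$ has finitely many isolated
points. It therefore suffices to show that $\cK_\n$ has finite length
whenever $\n$ lies above an admissible pair $(\p,\q)$. Suppose that its
length is infinite.

For $a,b\ge n$, the ideal $(\pi^a,\pi'^b)$ lies in $\n^n$. By the
Artin--Rees lemma, there is $c_0$ such that
$\cK_\n\cap\n^nC(U,V)_\n\subseteq\n^{n-c_0}\cK_\n$ for all $n\ge c_0$.
Consequently,
\[
 \ell\,\E(U_\p^a,V_\q^b)\ge\ell(\cK_\n/\n^{n-c_0}\cK_\n)\ge n-c_0
 \qquad(a,b\ge n).
\]
Take $X_0=V_\q^n$, or $X_0=V$ if $V$ is a vertex. For the other $X_i$,
take the $U_\p^a$ with $n\le a<2n$ that have no summand in common with
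$X_0$. By (T1), there are at least $n-1$ of them. We obtain
\[
 \sum_{i\ge1}\ell\,\E(X_i,X_0)\ge(n-1)(n-c_0).
\]

By (T1) and (T2), the number $e$ in Lemma~\ref{count} can be chosen
independently of $n$. In a chain of nonisomorphisms between summands of
the $X_i$, at least half of the objects come from the same one of $U$
and $V$, and the composites between successive such objects are
nonisomorphisms. By (T2), we can thus take $\nu$ bounded by a constant
multiple of $n$. Lemma~\ref{count} now bounds the same sum linearly in
$n$, a contradiction. The other order is treated in the same way.
\end{proof}

\section{One-parameter families}\label{sec:families}

Throughout this section, $A$ is not wild. We first examine a single
refinement, and then carry out the induction.

\subsection{Simple bimodules}

We use the following results on a connected hereditary $\kappa$-algebra
$\Xi$ of finite dimension. By \cite{DR}, it is representation-finite,
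tame or wild according as its valued graph is Dynkin, Euclidean or
neither.

If $\Xi$ is wild, there are a finite extension $K/\kappa$ and a full exact
$\kappa$-linear embedding of the finite-dimensional
$K\langle x,y\rangle$-modules into the $\Xi$-modules; see
\cite{Ringel} and \cite[Section~8]{CBendo}.

If $\Xi$ is tame, there is a homomorphism $\Xi\to T$ that identifies the
finite-dimensional $T$-modules with the regular $\Xi$-modules outside one
tube. Here $T$ is a hereditary order over its centre, which is a Dedekind
domain finitely generated over $\kappa$ \cite{CBregular}. In each
dimension, only finitely many indecomposable $\Xi$-modules are omitted.

Fix a stage and a finite set $\Sigma=\{Y_\alpha\}$ of pairwise
nonisomorphic vertices, with direct sum $Z$. An object \emph{lies over
$\Sigma$} if it is isomorphic in $\cA$ to a sum of copies of the
$Y_\alpha$.

\begin{proposition}\label{birth}
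Let $\N'$ be a refinement such that $L=\N(Z,Z)/\N'(Z,Z)$ is a simple
$\cA(Z,Z)$-bimodule. Then either $\cA'$ has only finitely many vertices
over $\Sigma$ of each size, or there is a family $U$, tubular in the
refined stage, with the following properties.

$(1)$ We have $U=Z_0+u$, where $Z_0$ lies over $\Sigma$ and
$u\in\N(Z_0,Z_0)\otimes\Gamma$. The $H_\p[j]$, for all admissible $\p$
and all $j$, are pairwise nonisomorphic in $\cA'$. Up to isomorphism in
$\cA'$, they include all but finitely many vertices over $\Sigma$ of each
size. For fixed $\p$, the size of $H_\p[j]$ is proportional to $j$.

$(2)$ We have $U_\p^a\cong H_\p[ra]^m$ and $\E'(H_\p[j],H_\q[j'])=0$.

$(3)$ If $V\in\cX$ and $\E'(U_\p^a,V)=0$ for all $a$, then
$\E'(H_\p[j],V)=0$ for all $j$. The same holds with the arguments
interchanged.

$(4)$ With $H_\p[0]=0$, there are short exact sequences of presentations
\[
 0\longrightarrow H_\p[j]\longrightarrow H_\p[j+1]\oplus H_\p[j-1]
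 \longrightarrow H_\p[j]\longrightarrow0\qquad(j\ge1).
\]

If $\kappa$ is algebraically closed, we can take $\Gamma=k[x]$ and
$r=m=1$.
\end{proposition}

We call these data a \emph{curve born at} the refinement $\N'$, and the
$H_\p[j]$ its \emph{members}. Discarding finitely many admissible points
preserves all the assertions.

\begin{proof}
We divide the proof into four steps.

\smallskip\noindent\emph{(1) The refined category over $\Sigma$.}
Put $B=\cA(Z,Z)$, $J=\rad B$ and $B/J=\prod_\gamma K_\gamma$. Then $L$ is
killed by $J$ on both sides and is a compositum $K_\alpha K_\beta$,
concentrated in the component from $\alpha$ to $\beta$. Every object over
$\Sigma$ is isomorphic to some $Z_0+u$, where $Z_0$ is a sum of copies of
the $Y_\gamma$ and $u\in\N(Z_0,Z_0)$. A morphism $Z_0+u\to Z_0'+u'$ in
$\cA'$ is a matrix $\theta$ over $B$ such that
\begin{equation}\label{eq:simple}
 \delta\theta+\theta u-u'\theta=0\qquad\text{as a matrix over }L.
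\end{equation}

The restriction of $\delta:B\to L$ to $J$ is a bimodule homomorphism.
If it is nonzero, it is surjective. Then \eqref{eq:conj} shows that
$Z_0+u$ and $Z_0$ are isomorphic in $\cA'$, and the first alternative
holds.

Otherwise, \eqref{eq:simple} depends only on $\theta$ modulo $J$.
Let $\cS$ be the category of matrices $u$ over $L$, with morphisms the
matrices over $B/J$ satisfying \eqref{eq:simple}. Reduction defines a
full and dense functor $\Psi$, with nilpotent kernel, from the objects
of $\cA'$ over $\Sigma$ to $\cS$. The indices
$\gamma\notin\{\alpha,\beta\}$ contribute one simple object each, and we
disregard them.

If $\alpha\ne\beta$, then $\delta$ vanishes on $B/J$, because it kills the
idempotents. Thus $\cS$ is the category of finite-dimensional modules
over a hereditary algebra $\Xi$ with two simple modules. If $\Xi$ is
representation-finite, the first alternative holds.

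If $\alpha=\beta$, then $L=K_\alpha$, and $\delta$ induces a
$\kappa$-derivation $\partial$ of $K_\alpha$. Letting $t$ act as
$\partial-u$ identifies $\cS$ with the category of finite-dimensional
modules over the skew polynomial ring $T=K_\alpha[t;\partial]$.
This principal ideal domain is finite over a central subring $\kappa[x]$.
Indeed, if $\partial=0$, take $x=t$. If $\partial\ne0$, then $\kappa$ has
characteristic $p>0$. A $\kappa$-linear relation among the derivations
$\partial^{p^i}$ gives a nonzero additive polynomial $g$ with
$g(\partial)=0$, and $x=g(t)$ is central. So $T$ is again a hereditary
order over a finitely generated Dedekind domain.

\smallskip\noindent\emph{(2) The algebra $\Xi$ is not wild.}
Suppose that it is. Two nonisomorphic absolutely simple
$K\langle x,y\rangle$-modules of dimension $n$ have an extension group of
dimension $n^2$ over $K$, and a full exact embedding is injective on
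extension groups. For large $n$, we obtain Hom-orthogonal $\Xi$-modules
$D,D'$ with endomorphism ring $K$ such that $\Ext^1_\Xi(D,D')$ maps onto
$K^3$ as a $K\otimes_\kappa K$-module. Let $\xi_1,\xi_2,\xi_3$ map to the
unit vectors. For a $\Lambda$-module $S$, form the extension of
$D\otimes_\kappa\bar S$ by $D'\otimes_\kappa\bar S$ with class
$\xi_1\otimes1+\xi_2\otimes x+\xi_3\otimes y$. Lifting the matrices of
$D$, $D'$ and the $\xi_i$ from $L$ to $\N$ gives a family $U$ over
$\Lambda$ that reduces to these extensions.

By Lemma~\ref{stage}(3), a morphism $U(S)\to U(S')$ reduces to a
homomorphism between the extensions. By orthogonality, this homomorphism
is determined by the maps induced on the end terms. These are two
$K$-linear maps $K\otimes_\kappa\bar S\to K\otimes_\kappa\bar S'$.
Compatibility with the classes shows that they are equal and commute
with $x$ and $y$. Lemma~\ref{functor} then shows that $A$ is wild,
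contrary to our assumption.

\smallskip\noindent\emph{(3) Construction of $U$.}
In the remaining cases, all but finitely many indecomposable objects of
$\cS$ in each dimension are modules over a hereditary order $T$ as above.
Choose a central subring $\kappa[x]$ over which $T$ is finite. Let $F$ be
the separable closure of $\kappa(x)$ in the fraction field of the centre
of $T$. Invert a nonzero polynomial $h\in\kappa[x]$, and let $\bar\Gamma$
be the integral closure of $\kappa[x]_h$ in $F$. For suitable $h$, the
following hold. The ring $\bar\Gamma$ is \'etale over $\kappa[x]$. The
order $T_h$ is maximal. As an object of $\cS$ with central
$\bar\Gamma$-action, $T_h$ has its component at $\gamma$ free over
$K_\gamma\otimes_\kappa\bar\Gamma$. The last condition follows from
generic freeness: the ring is a domain, because $K_\gamma/\kappa$ is
purely inseparable and $F/\kappa$ is separable.

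Lift $\bar\Gamma$ to a parameter ring $\Gamma$, and lift the matrix of
$T_h$ to an element $u\in\N(Z_0,Z_0)\otimes\Gamma$. For $U=Z_0+u$, we have
$\Psi U_\p^a=T_h\otimes_{\bar\Gamma}\bar S_\p^a$.

The centre of $T_h$ is purely inseparable over $\bar\Gamma$, so it has a
unique prime above $\p$. The completion of $T_h$ at $\p$ is therefore an
$m\times m$ matrix ring over a possibly noncommutative discrete valuation
ring $\Delta$ \cite[Section~17]{Reiner}. Its indecomposable modules of
finite length are the uniserial modules $(\Delta/\rad^j\Delta)^m$.
Choose presentations $H_\p[j]$ that reduce to them under $\Psi$.
If $\pi\Delta=\rad^r\Delta$, then (T1) holds in $\cA'$.

Consider a chain of nonisomorphisms between uniserial modules of length
at most $n$, with nonzero composite. Each map either increases the
colength of the image of the first module or decreases the length of that
image, and the opposite changes never occur. So the chain has fewer than
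$2n$ maps. Since $\Psi$ has nilpotent kernel, (T2) follows. Assertion (1)
holds, because each omitted prime carries only finitely many
indecomposable modules of each dimension. If $\kappa$ is algebraically
closed, then $\Xi$ has type $A_2$ when $\alpha\ne\beta$, and
$T=\kappa[t]$ when $\alpha=\beta$. This gives the last assertion.

\smallskip\noindent\emph{(4) Passage to the members.}
By \eqref{eq:poly} and Proposition~\ref{exceptional}, we may discard
finitely many points and assume that $\E'(U_\p^a,U_\q^b)=0$ throughout.
By Lemma~\ref{rigid}, every presentation isomorphic to $U_\p^a$ in $\cA'$
is isomorphic to it as a presentation. In particular,
$U_\p^a\cong H_\p[ra]^m$.

Exact sequences in $\cS$ split over $B/J$, so they are given by block
triangular matrices. For $j\le ra$, there is thus
$w\in\N(H_\p[ra-j],H_\p[j])$ such that
\[
 X=(H_\p[j]\oplus H_\p[ra-j])+w
\]
is isomorphic to $H_\p[ra]$ in $\cA'$. It follows that $X^m\cong U_\p^a$.
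The inclusion $H_\p[j]\to X$ is a morphism of presentations and splits in
$\cA$. As $\N'$ is an $\cA$-bimodule, the induced map
$\E'(X,V)\to\E'(H_\p[j],V)$ is surjective. This proves the first part of
(3). For the second part, use a projection onto $H_\p[j]$.

Applying (3) in both arguments completes the proof of (2). Finally, the
sequence in (4) exists for the uniserial $T$-modules. Lift it to a block
triangular presentation. By (2) and Lemma~\ref{rigid}, this presentation
is isomorphic to $H_\p[j+1]\oplus H_\p[j-1]$.
\end{proof}

\subsection{The induction}

\begin{proposition}\label{cover}
For every $d$, there are finitely many curves such that all but finitely
many indecomposable presentations of size at most $d$ are isomorphic to
members of these curves.
\end{proposition}

\begin{proof}
A \emph{marked stage} is a stage with finitely many curves, born at
distinct refinements in its defining chain, that satisfy the following
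conditions.

(a) The members of the curves are pairwise nonisomorphic vertices.
We denote the set of them by $\cH$. The remaining vertices are
represented by a finite set $\Sigma$.

(b) If $H$ is a member of a curve born at $\N^\flat$, then
$\E(H,X)=\E^\flat(H,X)$ and $\E(X,H)=\E^\flat(X,H)$ for all $X\in\cX$.

\smallskip\noindent
The families of these curves are tubular in the given stage, by (a) and
Proposition~\ref{birth}(2). We prove by induction on $n$ that, for every
marked stage, the conclusion holds for the indecomposable presentations
$X\in\cX$ of size at most $d$ with $\ell\,\N(X,X)\le n$. For $n<0$ there
is nothing to prove. The initial stage, without curves, is marked, and
$\ell\,\M(X,X)$ is bounded in terms of $d$. So this suffices.

\smallskip\noindent\emph{(1) We may assume that}
\begin{equation}\label{eq:isolated}
 \E(H,Y)=0=\E(Y,H)\qquad(H\in\cH,\ Y\in\cH\cup\Sigma).
\end{equation}
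Let $U$ be the family of a curve born at $\N^\flat$. Let $V$ be the family
of a curve born later, or a vertex in $\Sigma$. By
Proposition~\ref{birth}(1), formula \eqref{eq:poly} applies to $U$ and $V$,
in either order, at the refinement $\N^\flat$. By (b), the hypothesis of
Proposition~\ref{exceptional} holds in the present stage. Thus
$\E(U_\p^a,V_\q^b)$ and $\E(V_\q^b,U_\p^a)$ vanish apart from finitely
many pairs of points. By (b) and Proposition~\ref{birth}(3), the same is
true for the members. Between members of the same curve, $\E$ vanishes by
Proposition~\ref{birth}(2).

Discard the finitely many points that occur in an exceptional pair. Add
their members of size at most $d$ to $\Sigma$, and remove their other
members by restriction. No object of size at most $d$ is lost. The stage
is still marked. Every exceptional pair consists of discarded points, so
\eqref{eq:isolated} holds also for the vertices just added to $\Sigma$.

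There are finitely many subsets of $\Sigma$. Treating them separately and
restricting again, we need only consider those $X$ in which every vertex
of $\Sigma$ occurs as a summand in $\cA$. Let $Z$ be the sum of the
vertices in $\Sigma$. If $\N(Z,Z)=0$, then $\E$ vanishes on
$\cH\cup\Sigma$. By Lemma~\ref{rigid}, every indecomposable presentation
in $\cX$ is then isomorphic to an element of $\cH\cup\Sigma$, and we are
done. Assume that $\N(Z,Z)\ne0$.

\smallskip\noindent\emph{(2) The members split off after refinement.}
Let $\cJ$ be the ideal of $\cA$ generated by $\rad\cA(Z,Z)$ and by all
$\cA(H,Z)$ and $\cA(Z,H)$ with $H\in\cH$. Each generator is radical and
has source or target $Z$. Since $\rad\cA(Z,Z)$ is nilpotent, so is $\cJ$.
Let $\N'$ be any refinement containing $\cJ\N+\N\cJ$. We claim that every
$X\in\cX$ is isomorphic in $\cA'$ to $X_\Sigma\oplus H$, where $X_\Sigma$
lies over $\Sigma$ and $H$ is a sum of members. We also claim that (b)
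remains true for $\N'$.

Write $X\cong(Z_0\oplus H)+u$, where $Z_0$ is a sum of vertices in
$\Sigma$ and $u\in\N$. By \eqref{eq:isolated}, the off-diagonal part of
$u$ equals $-\delta\varphi$ for some off-diagonal $\varphi$, which belongs
to $\cJ$. By \eqref{eq:conj}, $X$ is isomorphic in $\cA'$ to
$(Z_0+u_1)\oplus(H+u_2)$. By \eqref{eq:isolated} and Lemma~\ref{rigid},
$H+u_2\cong H$. This proves the first claim.

For (b), we show that
\[
 \N(H,X)=\N'(H,X)+\delta\cA(H,X)\qquad(H\in\cH,\ X\in\cX).
\]
By the Leibniz rule, this condition is invariant under isomorphisms of
$X$ in $\cA'$, and it is additive in $X$. It holds for $X\in\cH$ and for
$X=Z_0$, by \eqref{eq:isolated}. Replacing $Z_0$ by $Z_0+u_1$ changes
$\delta\varphi$ by $-u_1\varphi\in\N\cJ\subseteq\N'$. So it holds for all
$X$, by the first claim. Thus $\E'(H,X)=\E(H,X)$. The other order is
symmetric.

\smallskip\noindent\emph{(3) Reduction of $n$.}
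Put $\N_1=\cJ\N+\N\cJ$. Suppose first that $\N_1(Z,Z)=\N(Z,Z)$. Then the
refinement $\N_1$ does not change the morphisms between objects over
$\Sigma$. By Step~(2), it is a marked stage with the same $\Sigma$ and
$\cH$, and \eqref{eq:isolated} still holds. We pass to this stage and
repeat. The successive ideals are contained in the nilpotent ideal $\cJ$,
whereas $\N(Z,Z)\ne0$ is unchanged. After finitely many repetitions,
we therefore have $\N_1(Z,Z)\ne\N(Z,Z)$.

Choose a maximal subbimodule of $\N(Z,Z)$ containing $\N_1(Z,Z)$, and let
$\N'$ be the subbimodule of $\N$ generated by it and $\N_1$. Then
$\N(Z,Z)/\N'(Z,Z)$ is simple. By Step~(2), every vertex of $\cA'$ belongs
to $\cH$ or lies over $\Sigma$. Apply Proposition~\ref{birth}, and add the
curve that it provides, if any. Apart from the members of the curves,
$\cA'$ has only finitely many vertices of size at most $d$. Restricting to
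these and to the members gives a marked stage that contains all the
presentations under consideration.

Each of these presentations $X$ has $Z$ as a summand in $\cA$. Hence
$\ell\,\N'(X,X)<\ell\,\N(X,X)\le n$, and the induction hypothesis applies.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We recall some facts about the Ziegler spectrum; see \cite{CBendo,Prest}.
The sets $\{M\mid\phi(M)\ne0\}$, with $\phi$ a coherent functor, form a
basis of open sets. An endofinite module is a direct sum of copies of
finitely many indecomposable modules, and these form a closed set.
In particular, points of finite length are closed. Every coherent functor
has a resolution
\begin{equation}\label{eq:coherent}
 0\longrightarrow\phi\longrightarrow N_0\otimes_A-\longrightarrow
 N_1\otimes_A-\longrightarrow N_2\otimes_A-\longrightarrow0
\end{equation}
with finitely generated right $A$-modules $N_i$.

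\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $A$ is not wild. Consider a curve with family $U$ over
$\Gamma$, and put $F=\coker U$. The $A$-module
$G=F\otimes_\Gamma Q_\Gamma$ is endofinite. Fix a finitely generated right
$A$-module $N$ and an admissible point $\p$, and put
\[
 g(j)=\ell\bigl(N\otimes_A\coker H_\p[j]\bigr)\qquad(j\ge0).
\]
Proposition~\ref{birth}(4) and right exactness give
$g(j+1)+g(j-1)\le2g(j)$. So the increments of $g$ do not increase.
For all but finitely many $\p$, Proposition~\ref{birth}(2) and
Lemma~\ref{genericlength} give
\[
 m\,g(ra)=a(\deg\pi)\,\lambda(N\otimes_AF)\qquad(a\ge0).
\]
Every block of $r$ consecutive increments starting at a multiple of $r$
then has the same sum. Hence all increments are equal, and
\[
 g(j)=\frac{j\deg\pi}{rm}\,\lambda(N\otimes_AF).
\]
Apply this to the three modules in \eqref{eq:coherent} and take the
alternating sum. It follows that a coherent functor vanishing on $G$
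vanishes on $\coker H_\p[j]$ for all $j$ and all but finitely many $\p$.

The minimal presentations of the modules in $\ind_dA$ are indecomposable
and of bounded size. By Proposition~\ref{cover}, we obtain the following
statement.

\smallskip\noindent
$(*)$ There are endofinite modules $G_1,\ldots,G_s$ and subsets
$\mathcal M_1,\ldots,\mathcal M_s$ covering all but finitely many elements
of $\ind_dA$, such that every coherent functor vanishing on $G_i$ vanishes
on all but finitely many elements of $\mathcal M_i$.

\smallskip
Let $G'$ be a generic module that is not a summand of any $G_i$. For each
$i$, there is a coherent functor $\phi_i$ with $\phi_i(G_i)=0$ and
$\phi_i(G')\ne0$. By $(*)$, the intersection of the corresponding open sets
contains only finitely many elements of $\ind_dA$. Removing these closed
points leaves a neighbourhood of $G'$ disjoint from $\ind_dA$. So every
generic module in the closure of $\ind_dA$ is among the finitely many
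indecomposable summands of the $G_i$. Thus $A$ is tame.

Suppose next that $A$ is wild, with bimodule $W$ and field $K$. Let
$c,t$ range over a set of representatives of the infinite field $\kappa$
in $k$. Put $F_c=W\otimes_\Lambda k[x]$, where $y$ acts on $k[x]$ as $c$.
The modules $F_c/(x-t)F_c$ are indecomposable and belong to $\ind_dA$ for
a fixed $d$. Put $G_c=F_c\otimes_{k[x]}Q_{k[x]}$. The
$K\langle x,y\rangle$-modules $K(x)$, with $y$ acting as $c$, are
indecomposable and pairwise nonisomorphic. Hence so are the $G_c$. They
are nonzero modules of finite length over $Q_{k[x]}$, so they are generic.
By Lemma~\ref{genericlength} and \eqref{eq:coherent}, a coherent functor
that vanishes on all $F_c/(x-t)F_c$ vanishes on $G_c$. Thus every $G_c$
lies in the closure of $\ind_dA$, and $A$ is not tame.

Finally, let $\kappa$ be algebraically closed and let $A$ be tame. Then
$A$ is not wild. In Proposition~\ref{birth}, we have $\Gamma=k[x]$ and
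$H_\p[a]\cong U_\p^a$, and we may choose the polynomials $\pi=x-c$.
The last assertion follows from Proposition~\ref{cover}, with the
cokernels of the families as the modules $F_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{general}]
The first assertion is Theorem~\ref{main} for the Artin $k'$-algebra
$A'=A\otimes_kk'$. Suppose that $A'$ is tame. Then it is not wild, so
$(*)$ holds for $A'$. For $M\in\ind_dA$, choose an indecomposable summand
$M'$ of $M\otimes_kk'$. It belongs to $\ind_dA'$. Since $k'$ is free over
$k$, the restriction of $M'$ to $A$ is a nonzero direct sum of copies of
$M$. Hence $M\mapsto M'$ is injective, and a coherent functor on
$A$-modules vanishes on $M$ if and only if it vanishes on $M'$.
Restriction to $A$ preserves endofiniteness, and composing a coherent
functor with restriction gives a coherent functor. Therefore $(*)$ holds
for $A$, with the restrictions of the $G_i$. As above, $A$ is tame.
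\end{proof}

\end{document}
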